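# Total positivity in the compactifications of symmetric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonnegative part of the De Concini–Procesi compactification of an arbitrary symmetric variety. We decompose it into explicitly parametrized cells and prove that the closure of each cell is semialgebraically homeomorphic to a closed ball. The same holds for every normal equivariant compactification of a reductive group. This extends the cell decomposition of He and the regularity theorem of He and Xie, both of which concern the wonderful compactification of an adjoint group.

## 0. Introduction

Let $G$ be a connected reductive group, split over $\mathbf R$, and let $G_{>0}$ be Lusztig's totally positive part [L]. For $G$ adjoint, He [H, 3.14, 3.16] determined the closure of $G_{>0}$ in the wonderful compactification $\bar G$ and cut it into cells. Galashin, Karp and Lam [GKL] proved that the nonnegative part of a flag variety is a regular CW complex (see also [BH]), and conjectured the same for He's cells. This was recently proved by He and Xie [HX]. Evens and Karp [EK] showed by another method that the nonnegative part of each orbit closure in $\bar G$ is a ball.

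The construction of De Concini and Procesi [DP] applies to every adjoint symmetric variety $G/H$, and $\bar G$ is one case of it. Bao [B] defined the nonnegative part of the open variety $G/H$ and decomposed it into cells, under a parity condition on the Satake diagram. Here we treat the compactifications, with no parity condition. For a normal equivariant compactification $X$ of $G/H$, let $X_{\ge0}$ be the closure of $G_{>0}\cdot z$, where $z$ is the base point of 2.1. We prove in 4.7 that *$X_{\ge0}$ is a regular CW complex with explicitly parametrized cells, and that $X_{\ge0}$ and all closed cells are semialgebraically homeomorphic to closed balls*, in the following cases:

- $X$ is the De Concini–Procesi compactification of any symmetric variety;
- $X$ is arbitrary and $G/H$ has no Hermitian factor. This includes every normal equivariant compactification of a reductive group.

When there are Hermitian factors, we need the condition $(*)$ of 4.6 on $X$; compactifications that fail it are not treated. In the cases excluded in [B] the usual base point has to be moved, and we do this in 1.4. Even for $\bar G$ and for flag varieties the conclusion is sharper than that of [GKL], [BH] and [HX], where topological balls are obtained from the Poincaré conjecture. We use neither that theorem, nor shellability, nor Kac–Moody groups.

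In 3.3 we show that the flow of each Chevalley generator either preserves a cell, or sweeps it onto a cell of one more dimension, or produces it in this way from a smaller cell. This gives the cell decomposition (3.6) and the closure relations (3.8). In 4.4 we show that being a manifold with boundary propagates backwards along such a flow. It is then enough to examine the largest cell of each orbit, near which the space is the product of a cell and a cone (3.7). Moving cells by positive unipotent elements is an idea from [R] and [H, 3.5], and collapses along these flows occur in the work of Hersh [Hr]. Links defined by a torus action are used in [GKL] and [BH].

## 1. Preliminaries

**1.1.** Varieties and actions are defined over $\mathbf R$, and orbits are meant in the algebraic sense. For a set of real points, a bar denotes closure in the usual topology. A semialgebraic set is *Euclidean* if it is semialgebraically homeomorphic to some $\mathbf R^n$, $n\ge0$.

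Fix a pinning $(T,B^+,B^-,x_i,y_i;\,i\in I)$, with $x_i(a)=\exp(ae_i)$ and $y_i(a)=\exp(af_i)$. We write $U^\pm$, $\Phi$, $\alpha_i$, $W$, $w_0$ as usual. Set $\dot s_i=x_i(-1)y_i(1)x_i(-1)$, and define $\dot w$ by reduced expressions. For $J\subset I$, let $P_J\supset B^+$ and $Q_J\supset B^-$ be the opposite standard parabolic subgroups, with unipotent radicals $U_{P_J}$, $U_{Q_J}$. Let $L_J$ be their common Levi subgroup, $L'_J$ its derived group and $\Phi_J$ its root system. Let $w_J$ be the longest element of $W_J$, and $W^J$ the set of minimal representatives of $W/W_J$.

Let $T_{>0}$ be the identity component of $T(\mathbf R)$. The monoid $G_{\ge0}$ is generated by $T_{>0}$ and the $x_i(a)$, $y_i(a)$ with $a>0$. Its subset $G_{>0}$ is Zariski dense in $G$, has $1$ in its closure, and satisfies $G_{\ge0}G_{>0}=G_{>0}$ [L]. We use three standard identities:

(a) $x_i(a)\dot s_i=y_i(a^{-1})\alpha_i^\vee(a)x_i(-a^{-1})$ for $a\ne0$;

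(b) $x_i(a)y_i(b)=y_i(b/r)\alpha_i^\vee(r)x_i(a/r)$ for $r=1+ab\neq0$;

(c) if $w\alpha_j=\alpha_i$, then $\mathrm{Ad}(\dot w)e_j=e_i$ and $\mathrm{Ad}(\dot w)f_j=f_i$.

**1.2.** In $\mathcal B=G/B^+$ put $\mathcal B_w=B^+\dot wB^+/B^+$, $\mathcal B^v=B^-\dot vB^+/B^+$ and $\mathcal R_{v,w}=\mathcal B^v\cap\mathcal B_w$. The last set is nonempty exactly when $v\le w$. Let $\mathcal B_{\ge0}$ be the closure of $G_{>0}B^+/B^+$. By [R], $\mathcal R_{v,w,>0}=\mathcal R_{v,w}\cap\mathcal B_{\ge0}$ is a connected component of $\mathcal R_{v,w}(\mathbf R)$.

Choose a reduced expression $w=s_{i_1}\cdots s_{i_n}$. Put $v_{(n)}=v$ and $v_{(m-1)}=\min(v_{(m)},v_{(m)}s_{i_m})$. Let $G_{v,w}$ be the set of products $g_1\cdots g_n$, where $g_m=\dot s_{i_m}$ if $v_{(m-1)}<v_{(m)}$, and $g_m\in y_{i_m}(\mathbf R_{>0})$ otherwise. By [MR, §11], $G_{v,w}\subset U^-\dot v$, and $g\mapsto gB^+$ gives a semialgebraic homeomorphism $\mathbf R_{>0}^{l(w)-l(v)}\to\mathcal R_{v,w,>0}$. For compatible reduced expressions, the definition gives:

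(a) If $v\le w<s_iw$, then $G_{v,s_iw}=y_i(\mathbf R_{>0})G_{v,w}$.

(b) If $w<ws_k$ and $v\le ws_k$, then $G_{v,ws_k}$ equals $G_{v,w}\,y_k(\mathbf R_{>0})$ when $vs_k>v$, and $G_{vs_k,w}\,\dot s_k$ when $vs_k<v$.

The automorphism of $G$ exchanging $x_i$ and $y_i$ preserves $\mathcal B_{\ge0}$ [L, 8.7]. So (a) implies:

(c) If $s_iv<v\le w$, then $x_i(\mathbf R_{>0})\mathcal R_{v,w,>0}=\mathcal R_{s_iv,w,>0}$.

Let $\pi^M:\mathcal B\to G/P_M$ be the projection. Repeated use of (b) gives two descriptions of $\Pi=\pi^M(\mathcal R_{v,w,>0})$.

(d) $\Pi=\pi^M(\mathcal R_{v',w'',>0})$ for some $w''$, where $v'$ is the longest element of $vW_M$. (If $k\in M$ and $vs_k>v$, first arrange $ws_k>w$, and then pass to $(vs_k,ws_k)$.)

(e) If $w=w_1w'$ with $w_1\in W^M$ and $w'\in W_M$, then $\Pi=\pi^M(\mathcal R_{v'',w_1,>0})$ for some $v''$. We have $v''=1$ if and only if $v\le w'$.

**1.3.** Let $(I_\bullet,\tau)$ be a Satake diagram, and put $w_\bullet=w_{I_\bullet}$ and $\tilde f_i=\mathrm{Ad}(\dot w_\bullet)f_{\tau i}$. Let $\theta$ be a real involution of $G$ that preserves $T$, is trivial on $L'_{I_\bullet}$, and satisfies
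$$\theta(e_i)=\zeta_i\tilde f_i\quad(i\notin I_\bullet),\qquad \zeta_i=\pm1,\qquad\zeta_i\zeta_{\tau i}=(-1)^{\langle2\rho_\bullet^\vee,\alpha_i\rangle}.$$
Here $2\rho^\vee_\bullet$ is the sum of the positive coroots of $L_{I_\bullet}$. Call the pair $\{j,\tau j\}$ *odd* if $\zeta_j\zeta_{\tau j}=-1$. We take $\zeta_i=-1$, except at one node of each odd pair. Every involution of $G_{\mathbf C}$ is conjugate to such a $\theta$; see [S] and [B, §2.1]. The assumption made in [B] is that there are no odd pairs.

Put $\mathfrak h=\mathfrak g^\theta$. Since $\theta$ sends $\Phi^+-\Phi_{I_\bullet}$ to negative roots, $\mathfrak g=\mathfrak b^-+\mathfrak h$.

**Lemma 1.4.** *There is a real element $N\in\mathfrak u^-$, equal to $0$ if there are no odd pairs, with the following properties.*

(a) *For $i\notin I_\bullet$, the algebra $\mathrm{Ad}(\exp N)\mathfrak h$ contains $e_i-c_i\tilde f_i$ for some $c_i>0$, with $c_i=1$ if $\tau i=i$.*

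(b) *The root components of $N$ commute with each other, and $N$ is the $\mathfrak u^-$-component of an element $Z\in\mathfrak g$ fixed by the normalizer of $\mathfrak h$ in $G$.*

Proof. We may work in one simple factor containing an odd pair $\{j,j'\}$, with $\zeta_j=1$ and $\zeta_{j'}=-1$. By the classification the pair is unique, and $(\mathfrak g,\mathfrak h)$ is one of
$$(\mathfrak{sl}_{p+q},\mathfrak s(\mathfrak{gl}_p\times\mathfrak{gl}_q))\ \ (q-p>0\text{ even}),\qquad(\mathfrak{so}_{2n},\mathfrak{gl}_n)\ \ (n\text{ odd}),\qquad(\mathfrak e_6,\mathfrak{so}_{10}\times\mathfrak{gl}_1).$$
In each case $\mathfrak h$ is conjugate to the Lie algebra of $L_{I-\{j\}}$, and $-w_0\alpha_j\neq\alpha_j$. So the centre of $\mathfrak h$ is a line, spanned by a real element $Z$ which is not conjugate to $-Z$. Hence the normalizer of $\mathfrak h$ fixes $Z$.

Both $\alpha_j$ and $\alpha_{j'}$ have coefficient $1$ in the highest root. Thus $\omega_j^\vee+\omega_{j'}^\vee$ defines a grading $\mathfrak g=\bigoplus_{d=-2}^2\mathfrak g_d$, with $\theta\mathfrak g_d=\mathfrak g_{-d}$. The element $\varpi=\omega^\vee_j-\omega^\vee_{j'}$ lies in $\mathfrak h$, and its centralizer is $\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2$. So $Z=Z_{-2}+Z_0+Z_2$, and each component commutes with $\mathfrak h\cap\mathfrak g_0$.

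In the three cases, $[\mathfrak g_0,\mathfrak g_0]^\theta$ is $\mathfrak{sl}_p\times\mathfrak{sl}_{q-p}$, $\mathfrak{sp}_{n-1}$ and $\mathfrak{so}_7$. These are semisimple, so $Z_0$ is a multiple of $\varpi$. For $e\in\mathfrak g_1$, the degree $-1$ part of $[Z,e+\theta e]=0$ reads
$$[Z_{-2},e]=-[Z_0,\theta e].$$
If $Z_0=0$, then $Z_{-2}$ commutes with $\mathfrak g_1$, hence with $\mathfrak g_1\oplus\mathfrak g_2$. This forces $Z_{-2}=0$, and then $Z=0$. So we may normalize $Z_0=2\varpi$. Put $N=Z_{-2}$. As $\mathfrak g_{-2}$ is abelian, (b) holds. The displayed identity gives
$$\mathrm{Ad}(\exp N)(e_j+\theta e_j)=e_j-\tilde f_j,\qquad \mathrm{Ad}(\exp N)(e_{j'}+\theta e_{j'})=e_{j'}-3\tilde f_{j'}.$$
For the other $i\notin I_\bullet$, the element $e_i-\tilde f_i\in\mathfrak h\cap\mathfrak g_0$ commutes with $N$. ∎

Subalgebras with $c_j\ne c_{\tau j}$ are the classical counterparts of the nonstandard quantum symmetric pairs; see [DNTY].

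## 2. The strata of an affine embedding

**2.1.** An *embedding* is a normal $G$-variety $X$ with a real point $z^\circ$ whose orbit is dense and whose stabilizer $H$ has Lie algebra $\mathfrak h$. We set
$$z=\exp(N)z^\circ,\qquad X_{\ge0}=\overline{G_{>0}\,z}\subset X(\mathbf R).$$
The set $X_{\ge0}$ contains $z$ and is stable under $G_{\ge0}$. If there are no odd pairs, then $z=z^\circ$, and for $X=G/G^\theta$ this is the definition of [B].

Until 4.5 we fix an affine embedding $\mathcal X$, realized as a closed subvariety of a real representation $V$. Since $B^-z^\circ$ is open, $\mathbf R[\mathcal X]=\bigoplus_{\lambda\in\Gamma}V_\lambda^*$ for a finitely generated monoid $\Gamma$ of dominant weights. A point $x$ defines, by evaluation, vectors $x^{(\lambda)}\in V_\lambda$. Let $\Delta_\lambda(x)$ be the coefficient of the highest weight vector in $x^{(\lambda)}$, normalized by $\Delta_\lambda(z)=\Delta_\lambda(z^\circ)=1$. Then $\Delta_\lambda(utx)=\lambda(t)\Delta_\lambda(x)$ for $u\in U^-$, $t\in T$. Since $\mathfrak t^\theta$ fixes $z^\circ$, we have $\theta\lambda=-\lambda$ for $\lambda\in\Gamma$.

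**2.2.** Call a cocharacter $\mu$ *admissible* if $\theta\mu=-\mu$, $\langle\mu,\alpha_i\rangle\le0$ for all $i$, and $\langle\mu,\lambda\rangle\ge0$ for all $\lambda\in\Gamma$. Put $F=\Gamma\cap\mu^\perp$ and $J_\mu=\{i\mid\langle\mu,\alpha_i\rangle=0\}$. The smallest weight of $\mu$ on $V_\lambda$ is $\langle\mu,\lambda\rangle$. Therefore $z_\mu=\lim_{s\to0}\mu(s)z$ exists, and:

(a) $z_\mu^{(\lambda)}=0$ for $\lambda\notin F$. For $\lambda\in F$ we have $\Delta_\lambda(z_\mu)=1$, and the weights of $z_\mu^{(\lambda)}$ lie in $\lambda-\mathbf N\Phi^+_{J_\mu}$. In particular $U_{P_{J_\mu}}$ fixes $z_\mu$.

The same holds for $z_\mu^\circ=\lim\mu(s)z^\circ$. This point lies in $U^-z_\mu$, because $\mathrm{Ad}(\mu(s))N$ converges. We use the known fact that every $G$-orbit of $\mathcal X$ contains $z^\circ_\mu$ for some admissible $\mu$ ([V], [T, §26]).

By (a), the ideal of the orbit $Gz_\mu$ is $\bigoplus_{\lambda\notin F}V_\lambda^*$. So the orbits are indexed by the finitely many subsets $F$ that arise in this way. We call these *faces*, and write $O_F$ for the orbit and $O_F^{\rm cl}$ for its Zariski closure.

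For a face $F$, let $\lambda_F$ be the sum of a finite set of generators of $F$. Put $\Delta_F=\Delta_{\lambda_F}$, $\mathcal X_F=\{\Delta_F\ne0\}$ and
$$M=M(F)=\{i\in I\mid\langle\alpha_i^\vee,\lambda_F\rangle=0\}.$$
Since $\theta\lambda_F=-\lambda_F$, the set $M$ contains $I_\bullet$ and is $\tau$-stable.

**Lemma 2.3.** *There is a closed $L_M$-stable subvariety $\Sigma\subset\mathcal X_F$ containing $z$ such that the action map $U_{Q_M}\times\Sigma\to\mathcal X_F$ is an isomorphism.*

Proof. By the local structure theorem ([BLV], [K, §2]), the subvariety
$$\Sigma^\circ=\{x\in\mathcal X_F\mid(e\Delta_F)(x)=0\text{ for all }e\in\mathrm{Lie}\,U_{P_M}\}$$
is $L_M$-stable, and $U_{Q_M}\times\Sigma^\circ\cong\mathcal X_F$. For such $e$ we have $ez^\circ=-\theta(e)z^\circ$ and $\theta(e)\in\mathfrak u^-$. Hence $z^\circ\in\Sigma^\circ$. This proves the lemma if $N=0$.

In general, write $N=N_1+N_2$ with $N_1\in\mathrm{Lie}\,L_M$ and $N_2\in\mathrm{Lie}\,U_{Q_M}$. By 1.4(b), $H\cap L_M$ fixes $N_2$. So
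$$\kappa(nlz^\circ)=\mathrm{Ad}(l)N_2\qquad(n\in U_{Q_M},\ l\in L_M)$$
is a well-defined morphism on $Q_Mz^\circ$. The orbit $L_Mz^\circ$ is dense in $\Sigma^\circ$. It is closed in $Gz^\circ$, because $L_M$ is $\theta$-stable [Ri]. Thus $Q_Mz^\circ=\mathcal X_F\cap Gz^\circ$, and any pole of $\kappa$ in $\mathcal X_F$ lies along a $G$-stable divisor.

Such a divisor is the Zariski closure of some $Gz_\mu^\circ$. Every $\Delta_\lambda$ that is nonzero on it is nonzero at $z^\circ_\mu$, so $B^-z^\circ_\mu$ is dense in it. A pole would make $\kappa(b\mu(s)z^\circ)$ unbounded as $s\to0$, for general $b\in B^-$. This is impossible, since $\mathrm{Ad}(\mu(s))N_2$ converges. By normality, $\kappa$ extends to $\mathcal X_F$.

Now $\Sigma=\{\exp(\kappa(x))x\mid x\in\Sigma^\circ\}$ is closed and $L_M$-stable, and $U_{Q_M}\times\Sigma\cong\mathcal X_F$. Taking $x=\exp(N_1)z^\circ$ and using $[N_1,N_2]=0$, we get $z\in\Sigma$. ∎

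**2.4.** Put $A_F=\Sigma\cap O_F^{\rm cl}$. The $(U^-\cap L_M)$-invariant functions on $A_F$ are the $U^-$-invariant functions on $\mathcal X_F\cap O^{\rm cl}_F$. They are spanned by the $\Delta_\lambda$ with $\lambda\in\mathbf ZF$, and these weights are characters of $L_M$. Hence $L'_M$ acts trivially on $A_F$, and the $\Delta_\lambda$ identify $A_F$ with the torus $\mathrm{Hom}(\mathbf ZF,\mathbf G_m)$.

If $\Gamma\cap\mu^\perp\supset F$, then $z_\mu\in\Sigma$, because $\Sigma$ is closed in $\mathcal X_F$ and $T$-stable. If $\Gamma\cap\mu^\perp=F$, then $z_\mu$ is the unit of $A_F$. So it depends only on $F$, and we denote it by $z_F$. Put
$$A_{F,>0}=T_{>0}z_F\cong\mathrm{Hom}(\mathbf ZF,\mathbf R_{>0}),\qquad J=J(F)=M\cup J_\mu.$$
The groups $L_M'$ and $U_{P_J}$ fix $z_F$. The next lemma shows that $J-M$ is the set of $j$ for which $x_j$ moves $z_F$, so $J$ does not depend on $\mu$.

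**Lemma 2.5.** *Let $j\in J-M$ and $k=\tau j$. Then $k\in J-M$, and for each $a\in\mathbf R$ there is $t\in T_{>0}$ with*
$$x_j(a)z_F=t\,\dot w_M\,y_k(c_ja)z_F.$$

Proof. Both $M$ and $J_\mu$ are $\tau$-stable and contain $I_\bullet$. So $k\in J-M$, and $\mu$ centralizes $e_j$ and $\tilde f_j$. Passing to the limit in 1.4(a) gives $e_jz_F=c_j\tilde f_jz_F$. This vector is nonzero, since $U_{Q_M}$ acts freely on $\mathcal X_F$.

For $m\in M$, the coroot $\alpha_m^\vee$ fixes $z_F$, so $\langle\alpha_m^\vee,\alpha_j+w_\bullet\alpha_k\rangle=0$. If $m\notin I_\bullet$, both summands pair nonpositively with $\alpha_m^\vee$, so $\langle\alpha^\vee_m,w_\bullet\alpha_k\rangle=0$. Thus $w_\bullet\alpha_k$ is dominant for $L_M$, and therefore equals $w_M\alpha_k$. By 1.1(c), applied to $w_\bullet w_M$, we get $\tilde f_j=\mathrm{Ad}(\dot w_M)f_k$.

If $[e_j,\tilde f_j]=0$, the formula follows with $t=1$. Otherwise $[e_j,\theta e_j]$ is a nonzero vector of $\theta$-fixed weight on which $\theta$ acts by $-1$. The $\theta$-fixed roots are those of $L_{I_\bullet}$, and $\theta$ is trivial on their root spaces. So the weight is $0$. This means that $k=j$, $\tilde f_j=f_j$ and $c_j=1$. Then $z_F$ is fixed by $\exp\mathbf R(e_j-f_j)$, and in $SL_2$ we have $x_j(a)\in\alpha_j^\vee(\sqrt{1+a^2})\,y_j(a)\,SO_2$. ∎

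## 3. The cell decomposition of $\mathcal X_{\ge0}$

**3.1.** Let $F$ be a face, let $v=v_1w_M$ with $v_1\in W^J$, and let $w\ge v$. Put
$$D_{v,w}=\{g\in U^-\dot vT_{>0}\mid gB^+\in\mathcal R_{v,w,>0}\},\qquad Y_F^{v,w}=D_{v,w}\,z_F.$$
We call the sets $Y_F^{v,w}$ *cells*, and denote their union by $\mathcal C$. They are stable under $T_{>0}$. The cell $Y_F=Y_F^{w_M,w_0}$ is the *top cell* of $F$.

Let $U^+_v=U^+\cap\dot v^{-1}U^-\dot v$. Its roots are those of $\Phi_M^+$, together with some roots outside $\Phi_J$. So $U_v^+$ fixes $A_F$ pointwise. Since $D_{v,w}=G_{v,w}T_{>0}U_v^+$, we have
$$Y_F^{v,w}=G_{v,w}T_{>0}\,z_F.$$

**Lemma 3.2.** *The rule $(u\dot vB^+,a)\mapsto u\dot va$, for $u\in U^-$, defines a locally closed embedding $\mathcal B^v\times A_F\to\mathcal X$. It maps $\mathcal R_{v,w,>0}\times A_{F,>0}$ onto $Y_F^{v,w}$. Hence $Y_F^{v,w}$ is locally closed and Euclidean, of dimension $l(w)-l(v)+\operatorname{rank}\mathbf ZF$. Cells with different indices are disjoint.*

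Proof. The map is well defined by 3.1, and we may take $u\in U^-\cap\dot vU^-\dot v^{-1}$. Then $\dot v^{-1}u\dot v$ runs over a closed subgroup of $U_{Q_M}$, so the map is an embedding by 2.3.

A point $p\in Y_F^{v,w}$ lies in $O_F$, so it determines $F$. Since $v_1\Phi_J^+\subset\Phi^+$, 2.2(a) shows:

(a) for $\lambda\in F$, the unique maximal weight of $p^{(\lambda)}$ is $v_1\lambda$.

Taking $\lambda=\lambda_F$, we see that $p$ determines $v_1W_M$, hence $v$. Then it determines $w$. ∎

Let $\xi$ be one of the homomorphisms $x_i$, $y_i$. A cell $Y$ is *$\xi$-initial* if $Y^+=\xi(\mathbf R_{>0})Y$ is a cell of dimension $\dim Y+1$. In that case $Y^+$ is called *$\xi$-swept*. A cell is *$\xi$-stable* if $\xi(\mathbf R)Y=Y$.

**Proposition 3.3.** *For each $\xi$, every cell is $\xi$-initial, $\xi$-swept or $\xi$-stable. Every cell other than a top cell is $\xi$-initial for some $\xi$.*

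Proof. Let $Y=Y^{v,w}_F$. We use repeatedly that a connected group preserving $\mathcal R_{v,w}(\mathbf R)$ preserves $\mathcal R_{v,w,>0}$.

Take $\xi=y_i$. If $s_iw>w$, then $Y^+=Y_F^{v,s_iw}$ by 1.2(a). If $s_iw<w$ and $v\le s_iw$, then $Y$ is therefore swept. If $s_iw<w$ and $v\not\le s_iw$, then $\mathcal R_{v,w}=\mathcal B^v\cap(\mathcal B_w\cup\mathcal B_{s_iw})$ is stable under $y_i$, so $Y$ is stable.

Now take $\xi=x_i$. Let $U'=U_{Q_{\{i\}}}$, which is normalized by $x_i$. Write an element of $D_{v,w}$ as
$$g=u\,y_i(b)\,\dot v\,t,\qquad u\in U',\quad t\in T_{>0}.$$
If $s_iv<v$, we may take $b=0$ after changing $g$ by an element of $U_v^+$. If $s_iv>v$, then $b$ depends only on $gB^+$, and there are two possibilities.

- If $s_iv\le w$, then $b>0$, by 1.2(c) and 1.1(a).
- If $s_iv\not\le w$, then $\mathcal R_{v,w}=(\mathcal B^v\cup\mathcal B^{s_iv})\cap\mathcal B_w$ is stable under $x_i$. Here $b=0$, since otherwise $x_i(-1/b)gB^+\in\mathcal B^{s_iv}$.

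Either $s_iv_1\in W^J$, or $v_1^{-1}\alpha_i=\alpha_j$ for some $j\in J$. This leaves three cases.

*Case 1: $s_iv_1\in W^J$.* The positive root $\beta=\pm v^{-1}\alpha_i$ lies outside $\Phi_J$, so the root subgroup $U_\beta$ fixes $z_F$.

Suppose that $s_iv<v$, and put $v'=s_iv$. For $a>0$, 1.1(a) gives $x_i(a)g\in U^-\dot v'T_{>0}U_\beta$. By 1.2(c), the set $x_i(\mathbf R_{>0})Y$ lies in $Y_F^{v',w}$ and maps onto $\mathcal R_{v',w,>0}$. Varying $t$ shows that it contains the whole fibres of this map. So $Y^+=Y_F^{v',w}$.

Suppose that $s_iv>v$. If $s_iv\le w$, then $Y$ is swept. Otherwise $b=0$ and $x_i(a)g\in U'\dot vtU_\beta$ for all real $a$, so $Y$ is stable.

*Case 2: $v_1^{-1}\alpha_i=\alpha_j$ with $j\in M$.* Define $k\in M$ by $\alpha_k=-w_M\alpha_j$, so that $s_iv=vs_k<v$. Let $\varphi=\pi^{\{k\}}$. It maps $\mathcal B^v$ isomorphically onto an $x_i$-stable subvariety of $G/P_{\{k\}}$. The group $\dot v^{-1}x_i(\mathbf R)\dot v=y_k(\mathbf R)$ acts trivially on $A_F$. Hence the embedding $\varphi(\mathcal B^v)\times A_F\to\mathcal X$ of 3.2 commutes with $x_i$, acting on the first factor.

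If $ws_k>w$, then 1.2(c) and 1.2(b) give
$$x_i(\mathbf R_{>0})\varphi(\mathcal R_{v,w,>0})=\varphi(\mathcal R_{vs_k,w,>0})=\varphi(\mathcal R_{v,ws_k,>0}).$$
So $Y^+=Y_F^{v,ws_k}$. If $ws_k<w$ and $v\le ws_k$, then $Y$ is swept. If $ws_k<w$ and $v\not\le ws_k$, then $\varphi(\mathcal R_{v,w})=\varphi(\mathcal B^v)\cap\varphi(\mathcal B_w)$ is stable under $x_i$, so $Y$ is stable.

*Case 3: $v_1^{-1}\alpha_i=\alpha_j$ with $j\in J-M$.* Put $k=\tau j$. The roots $\beta=v^{-1}\alpha_i=w_M\alpha_j$ and $v\alpha_k$ are positive. We show that $Y^+=Y_F^{v,ws_k}$ when $ws_k>w$. This suffices, because $ws_k<w$ implies $v\le ws_k$.

Put $\tilde x(c)=\dot v^{-1}x_i(c)\dot v$. It equals $\dot w_M^{-1}x_j(c)\dot w_M$, by 1.1(c). Recall that $b\ge0$. For $a$ in the interval $1+ab>0$, 1.1(b) gives
$$x_i(a)g=g'\,\tilde x(a'),\qquad g'\in U^-\dot vT_{>0},\qquad a'=\frac a{(1+ab)\beta(t)}.$$
On this interval $g'B^+=x_i(a)gB^+$ stays in $\mathcal R_{v,w}$, so $g'\in D_{v,w}$. Positive $a$ give positive $a'$, and negative $a$ give all negative $a'$. Therefore
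$$x_i(\mathbf R_{>0})D_{v,w}=D_{v,w}\,\tilde x(\mathbf R_{>0}).$$
By 2.5, $x_i(\mathbf R_{>0})Y=D_{v,w}\,y_k(\mathbf R_{>0})z_F$.

Since $v\alpha_k>0$, the set $D_{v,w}\,y_k(\mathbf R_{>0})$ lies in $U^-\dot vT_{>0}$, and $U_v^+\subset U_{P_{\{k\}}}$. So by 1.2(b) this set lies in $D_{v,ws_k}$ and contains $G_{v,ws_k}T_{>0}$. This proves that $Y^+=Y_F^{v,ws_k}$.

Finally, if $w\ne w_0$, then $Y$ is $y_i$-initial for some $i$. If $v_1\ne1$, then $Y$ is $x_i$-initial for some $i$, by Case 1. ∎

**3.4.** Swept and stable cells are preserved by $\xi(\mathbf R_{>0})$, and initial cells are not. We deduce:

(a) $\mathcal C$ is stable under $G_{\ge0}$.

(b) If $p$ lies in a $\xi$-initial cell and $a>0$, then $\xi(-a)p\notin\mathcal C$.

(c) If $Y$ is $\xi$-initial, the action map $\mathbf R_{>0}\times Y\to Y^+$ is a homeomorphism. Indeed it is bijective by (b), and invariance of domain applies.

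(d) For any real point $p$, the set $\{a\mid\xi(a)p\in\mathcal C\}$ is empty, or $\mathbf R$, or a closed half-line.

**3.5.** Fix a face $F$, with $M=M(F)$. Define the $Q_M$-equivariant map $\pi:\mathcal X_F\to G/P_M$ by $\pi(n\sigma)=nP_M$, for $n\in U_{Q_M}$ and $\sigma\in\Sigma$. By 3.2(a), a cell $Y_{F'}^{v,w}$ meets $\mathcal X_F$ if and only if $F'\supset F$ and $v\in W_M$. In that case it is contained in $\mathcal X_F$. Since $z_{F'}\in\Sigma$, we then have

(a) $\pi(gtz_{F'})=gP_M$ and $\Delta_\lambda(gtz_{F'})=\lambda(t)$, for $g\in U^-\dot v$, $t\in T_{>0}$ and $\lambda\in F$.

**Theorem 3.6.** *$\mathcal X_{\ge0}$ is the disjoint union of the cells $Y_F^{v,w}$. It is the closure of the cell $Y_\Gamma$.*

Proof. Each $z_F$ lies in $\mathcal X_{\ge0}$, hence so does each top cell $Y_F=G_{1,w_0w_M}T_{>0}z_F$. By 3.3, every cell of $F$ lies in the closure of $Y_F$. So $\mathcal C\subset\mathcal X_{\ge0}$. As $z=z_\Gamma\in\mathcal C$, 3.4(a) gives $G_{>0}z\subset\mathcal C\cap O_\Gamma\subset\overline{Y_\Gamma}$. It remains to show that every $p\in\mathcal X_{\ge0}$ lies in $\mathcal C$. Let $p\in O_F$.

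Assume first that $\Delta_F(p)\ne0$. Then $p=na$ with $n\in U_{Q_M}$ and $a\in A_F$. Since $p$ is a limit of points of $\mathcal C$, 3.5(a) shows that $a\in A_{F,>0}$ and $nP_M\in\pi^M(\mathcal B_{\ge0})$. By 1.2(d), $nP_M=gP_M$ with $g\in G_{w_M,w}$ for some $w$. Then $g\in nL'_M$, so $p=ga\in Y_F^{w_M,w}$.

In general, take a reduced expression $s_{i_1}\cdots s_{i_n}$ of $w_0$, and put $p_m=x_{i_m}(a_m)\cdots x_{i_n}(a_n)p$, so that $p_{n+1}=p$. Since $B^-U^+$ is dense in $G$, the polynomial $\phi_1=\Delta_F(p_1)$ is nonzero. By the first case, $p_1\in\mathcal C$ whenever the $a$'s are positive and $\phi_1\ne0$.

Suppose that $p_m\in\mathcal C$ whenever the $a$'s are positive and a nonzero polynomial $\phi_m(a_m,\dots,a_n)$ does not vanish. Let $\phi_{m+1}$ be a nonzero coefficient of $\phi_m$ as a polynomial in $a_m$. Where $\phi_{m+1}\ne0$, we have $x_{i_m}(a_m)p_{m+1}\in\mathcal C$ for all small $a_m>0$. So $p_{m+1}\in\mathcal C$ there, by 3.4(d). After $n$ steps we obtain $p\in\mathcal C$. ∎

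**3.7.** We now describe a neighbourhood of the top cell $Y_F$. Put $d=w_0w_M$. The map $\pi^M$ is injective on $\bigsqcup_{w_1\in W^M}\mathcal B_{w_1}$, and it embeds $G_{1,d}\cong\mathcal R_{1,d,>0}$ as an open subset $\mathcal P$ of $(G/P_M)(\mathbf R)$. Hence the action map $G_{1,d}\times\Sigma(\mathbf R)\to\pi^{-1}(\mathcal P)$ is a homeomorphism.

Let $\Omega=\mathcal X_{\ge0}\cap\pi^{-1}(\mathcal P)$, an open subset of $\mathcal X_{\ge0}$. By 3.5 and 1.2(e), it is the union of the cells
$$Y_{F'}^{v,dw'}=G_{1,d}\,Y_{F'}^{v,w'},\qquad F'\supset F,\quad v\le w'\in W_M.$$
The cells $Y_{F'}^{v,w'}$ appearing here lie in $\Sigma$. Their union $\mathcal N$ therefore satisfies $\Omega\cong G_{1,d}\times\mathcal N$, and is closed in $\Sigma(\mathbf R)$.

Choose a subtorus of the centre of $L_M$ whose positive part $S$ maps bijectively onto $A_{F,>0}$. Put $\mathcal N_0=\{x\in\mathcal N\mid\Delta_\lambda(x)=1\text{ for all }\lambda\in F\}$. Then
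$$\Omega\cong G_{1,d}\times S\times\mathcal N_0.$$
The cell $Y_F$ corresponds to the point $z_F\in\mathcal N_0$. Each other cell in $\Omega$ has $F'\neq F$, and corresponds to
$$Y_0=Y_{F'}^{v,w'}\cap\mathcal N_0\cong\mathcal R_{v,w',>0}\times\mathrm{Hom}(\mathbf ZF'/\mathbf ZF,\mathbf R_{>0}).$$

Let $\mu$ define $F$, and put $\nu=\sum_{x\in W_M}x\mu$. This cocharacter is central in $L_M$ and vanishes on $F$. It is positive on $\Gamma-F$, because $\langle x\mu,\lambda\rangle\ge\langle\mu,\lambda\rangle$ for dominant $\lambda$. As an $L_M$-module, $\mathbf R[\Sigma]$ is generated by the functions $\Delta_\lambda/\Delta_F^n$. So $\nu$ grades it nonnegatively, with degree zero part spanned by the $\Delta_\lambda$, $\lambda\in\mathbf ZF$.

Choose homogeneous generators $\phi_l$ over the degree zero part, of degrees $d_l>0$, and put $\rho=\sum_l|\phi_l|^{1/d_l}$. On $\mathcal N_0$ the function $\rho$ is proper, vanishes only at $z_F$, and satisfies $\rho(\nu(s)x)=s\rho(x)$ for $s>0$. On $Y_0$, the group $\nu(\mathbf R_{>0})$ acts by nontrivial translations of the second factor. We conclude:

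(a) $z_F\in\overline{Y_0}$, and $Y_0\cap\rho^{-1}(\epsilon)\cong Y_0/\nu(\mathbf R_{>0})$ is Euclidean for every $\epsilon>0$.

**Proposition 3.8.** *The closure of a cell $Y$ is a union of cells. The cells that it contains are determined recursively as follows.*

(a) *The top cell $Y_F$ lies in $\overline Y$ if and only if $Y$ is one of the cells of $\Omega$ listed in 3.7.*

(b) *A $\xi$-initial cell $Y'$ lies in $\overline Y$ if and only if $Y$ is not $\xi$-stable and $Y'^+\subset\overline{\xi(\mathbf R_{>0})Y}$.*

Proof. We show, by descending induction on $\dim Y'$, that a cell $Y'$ meeting $\overline Y$ lies in $\overline Y$. For a top cell, this and (a) follow from 3.7.

Let $Y'$ be $\xi$-initial and $p\in Y'\cap\overline Y$. By 3.4(b), $Y$ is not $\xi$-stable. So $Y$ is one of a pair $Y^0$, $Y^+=\xi(\mathbf R_{>0})Y^0$, with $Y^0$ initial. If a point of $Y'$ is a limit of points $\xi(a_n)q_n$ with $q_n\in Y^0$ and $a_n>0$, then $a_n\to0$, again by 3.4(b). Hence $Y'\cap\overline{Y^0}=Y'\cap\overline{Y^+}$.

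Now $\xi(1)p\in Y'^+\cap\overline{Y^+}$, so $Y'^+\subset\overline{Y^+}$ by induction. This inclusion implies $Y'\subset\overline{Y^+}$, and so $Y'\subset\overline{Y^0}$. The same argument proves (b). ∎

## 4. Regularity

**4.1.** In this section all sets, maps and homeomorphisms are semialgebraic. We use the following results.

- *Hardt's theorem* [BCR, 9.3.2]. A continuous map is a trivial bundle over each piece of a finite partition of the target, compatibly with finitely many given subsets of the source.
- *Triangulation* [C, Chapter 4]. Given a continuous function on a compact set, there is a triangulation, compatible with given subsets, on whose simplices the function is affine. The link of a point is a semialgebraic invariant.
- *The semialgebraic Hauptvermutung* [SY]. Semialgebraically homeomorphic compact polyhedra are PL homeomorphic.

We say that $Y$ is *regular* at $p\in\overline Y$ if, near $p$, the set $\overline Y$ is semialgebraically a manifold with boundary, and its boundary is $\overline Y-Y$. By the results above, this is equivalent to the same condition in the PL sense, in any triangulation of a neighbourhood compatible with $Y$. In particular, the set of points where $Y$ is not regular is semialgebraic. The link of a simplex in a PL manifold is a PL sphere or ball [RS]. Therefore:

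(a) $Y\times\mathbf R^k$ is regular at $(p,0)$ if and only if $Y$ is regular at $p$.

The next lemma is a case of the uniqueness of PL compactifications of semialgebraic manifolds (compare [SY]). We include the short proof.

**Lemma 4.2.** *Let $Y$ be Euclidean, with compact closure, and regular at every point of $\overline Y$. Then $\overline Y$ is homeomorphic to a closed ball with interior $Y$.*

Proof. Let $n=\dim Y>0$. Triangulate $\overline Y$ and choose a PL collar of its boundary. Let $\rho:\overline Y\to[0,1]$ be the collar coordinate, extended by $1$. Then $\overline Y\cong\{\rho\ge\epsilon\}$ for $0<\epsilon<1$.

Identify $Y$ with $S^n-\{\infty\}$, and extend $\rho$ continuously by $\rho(\infty)=0$. Triangulate this function on $S^n$. The resulting polyhedron is a PL sphere, by the Hauptvermutung. For small $\epsilon$, the set $\{\rho\le\epsilon\}$ is a cone neighbourhood of a vertex, hence a PL $n$-ball. By Newman's theorem [RS, 3.13], $\{\rho\ge\epsilon\}$ is a PL ball as well. ∎

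**Lemma 4.3.** *Let $p\in\overline Y-Y$. Let $\rho\ge0$ be continuous on a compact neighbourhood of $p$ in $\overline Y$, and vanish only at $p$. Put $Y_\epsilon=Y\cap\rho^{-1}(\epsilon)$.*

(a) *If $Y$ is regular at $p$, then $Y_\epsilon$ is Euclidean for small $\epsilon>0$.*

(b) *If $Y_\epsilon$ is Euclidean for small $\epsilon>0$, and $Y$ is regular at all other points of $\overline Y$ near $p$, then $Y$ is regular at $p$.*

Proof. Triangulate $\rho$ compatibly with $Y$. For small $\epsilon$, the set $\{\rho\le\epsilon\}$ is the cone over $\overline{Y_\epsilon}$, and $Y$ corresponds to the cone over $Y_\epsilon$ with its vertex removed. So $Y$ is regular at $p$ if and only if $\overline{Y_\epsilon}$ is a PL ball with interior $Y_\epsilon$. This gives (a). In (b), $Y_\epsilon$ is regular everywhere by 4.1(a), and 4.2 applies. ∎

**Proposition 4.4.** *Let $Q\subset\mathbf R^m$, and let $h:Q\to\mathbf R$ be continuous. Let $Y^0$ be the graph of $h$, and $Y^+=\{(q,a)\mid q\in Q,\ a>h(q)\}$. Let $E$ be the set of points at which $Y^0$ or $Y^+$ fails to be regular. Assume that each $(q,a)\in E$ satisfies $q\notin Q$, and $(q,a')\notin\overline{Y^+}$ for all $a'<a$. Then $E$ is empty.*

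Proof. Suppose not. The set $E$ projects injectively to $\mathbf R^m$. Choose a coordinate projection $\mathbf R^m\to\mathbf R^{\dim E}$ under which the image of $E$ contains an open ball. After shrinking the ball, $\mathbf R^{m+1}$ is trivial over it, compatibly with $Y^0$, $Y^+$ and $E$. By 4.1(a), a fibre is again a counterexample. So we may assume that $E$ is finite and contains the origin $p$. Then $0\notin Q$, and $(0,a)\in\overline{Y^+}$ exactly when $a\ge0$.

Put $r=|q|$. By Hardt's theorem, there are $a_0\in(0,1)$ and an integer $k>0$ such that the map $(r,a):\mathbf R^{m+1}\to\mathbf R^2$ is trivial, compatibly with $Y^0$ and $Y^+$, over
$$\Theta=\{(r,a)\mid0<a<a_0,\ 0<r<a^k\}.$$
After increasing $k$ and decreasing $a_0$, we may also assume that $Y^+$ has no point with $-a_0<a<0$ and $r<|a|^k$. Let $\Lambda$ be the fibre of $Y^+$ over a point of $\Theta$.

By assumption, $Y^+$ is regular at $(0,a)$ for $a>0$. Apply Hardt's theorem to the coordinate $a$, compatibly with $Y^+$ and the axis $r=0$. With 4.1(a), it shows that for all but finitely many $a\in(0,a_0)$ the slice $\{q\in Q\mid h(q)<a\}$ has $0$ in its closure and is regular there. By 4.3(a), $\Lambda$ is Euclidean.

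Now let $\rho=\max(r^{1/(k+1)},|a|)$, let $0<\epsilon<a_0$, and put $\delta=\epsilon^{k+1}$. The set $\rho^{-1}(\epsilon)$ is the boundary of the cylinder $r\le\delta$, $|a|\le\epsilon$. We have $h>-\epsilon$ where $r\le\delta$, and $\Lambda\cong\{q\in Q\mid r=\delta,\ h(q)<\epsilon\}$.

The set $Y^+\cap\rho^{-1}(\epsilon)$ is the union of the two closed subsets
$$\{r=\delta,\ h(q)<a\le\epsilon\}\qquad\text{and}\qquad\{0<r\le\delta,\ h(q)<a=\epsilon\}.$$
The first is $\Lambda\times(0,1]$, by rescaling $a$. The second is $\Lambda\times(0,1]$, by triviality over $\Theta$. They are glued along $\Lambda\times\{1\}$, so their union is $\Lambda\times\mathbf R$.

The set $Y^0\cap\rho^{-1}(\epsilon)$ is the part of $Y^0$ over the path
$$\{(\delta,a)\mid-\epsilon<a\le\epsilon\}\cup\{(r,\epsilon)\mid\delta\ge r>0\}.$$
The part of $Y^0$ over the shorter path $\{(\delta,a)\mid-\epsilon<a<\epsilon\}$ is homeomorphic to $\Lambda$. The two paths agree up to a point $(\delta,\epsilon')\in\Theta$ with $\epsilon'<\epsilon$, and from that point on each is a half-open arc in $\Theta$. Triviality over $\Theta$ gives a homeomorphism between the parts of $Y^0$ over these two arcs which is the identity over $(\delta,\epsilon')$. Extending it by the identity, we get $Y^0\cap\rho^{-1}(\epsilon)\cong\Lambda$.

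By 4.3(b), both $Y^0$ and $Y^+$ are regular at $p$. This is a contradiction. ∎

**Theorem 4.5.** *Every cell $Y$ of $\mathcal X_{\ge0}$ is regular at every point of $\overline Y$.*

Proof. We show that every cell $Y$ is regular at the points of every cell $Y'\subset\overline Y$, by descending induction on $\dim Y'$. Let $p\in Y'$. By 3.8, a small neighbourhood of $p$ meets only $Y'$ and cells of larger dimension. So in this neighbourhood every cell is regular outside $Y'$. The case $Y=Y'$ follows from 3.2.

If $Y'$ is a top cell, apply 3.7(a), 4.1(a) and 4.3(b).

Otherwise $Y'$ is $\xi$-initial for some $\xi$. By 3.8, $Y$ is one of a pair $Y^0$, $Y^+=\xi(\mathbf R_{>0})Y^0$, with $Y^0$ initial. The point $p$ is not fixed by $\xi$. Take a small ball $D$ around $p$ in a hyperplane of $V$ transverse to the flow. For small $\eta>0$, the map $(q,a)\mapsto\xi(a)q$ is a homeomorphism from $D\times(-\eta,\eta)$ onto a neighbourhood of $p$ in $V$. By 3.4(b), we may shrink $D$ so that $\xi(-\eta/2)D$ misses $\mathcal X_{\ge0}$.

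In these coordinates, $Y^0$ is the graph of a function $h$ on a subset $Q\subset D$, and $Y^+$ is the region above the graph. The function $h$ is continuous, because $\eta-h(q)$ is the first coordinate of $\xi(\eta)q\in Y^+$ under 3.4(c).

Suppose that $Y^0=Y'$. This is a locally closed manifold, so near $p$ the pair $(\overline{Y^+},Y^+)$ is the product of $Y'$ with $(\mathbf R_{\ge0},\mathbf R_{>0})$. Thus $Y^+$ is regular at $p$.

Suppose that $Y^0\ne Y'$. By 3.4(b), each point of $Y'$ or of $Y^0$ is the lowest point of $\mathcal X_{\ge0}$ on its vertical line. So the vertical lines through $Y'$ miss $Y^0$. After identifying $D$ with $\mathbf R^m$ and $(-\eta,\eta)$ with $\mathbf R$, the hypothesis of 4.4 holds. Hence $Y^0$ and $Y^+$ are regular at $p$. ∎

**4.6.** Now let $X$ be a complete embedding. We consider the following condition.

$(*)$ Every orbit has a $G$-stable open neighbourhood carrying an ample $G$-linearized real line bundle, on whose fibre at $z^\circ$ the algebra $\mathfrak h$ acts trivially.

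The De Concini–Procesi compactification satisfies $(*)$, since it is constructed as the closure of the orbit of an $\mathfrak h$-fixed vector in a projective space [DP]. If $\mathfrak h\cap[\mathfrak g,\mathfrak g]$ is semisimple, that is, if there is no Hermitian factor, then every $X$ satisfies $(*)$. Indeed, neighbourhoods with ample linearized bundles exist by [Su]. They can be made real by intersecting and tensoring with their conjugates, and a power of the bundle can then be twisted by a character of $G$.

Each orbit $O$ of $X$ contains a limit $z_O=\lim_{s\to0}\mu(s)z$, where $\mu$ is antidominant and $\theta\mu=-\mu$. Put
$$M_O=\{i\mid y_i\text{ fixes }z_O\},\qquad J_O=M_O\cup\{j\mid x_j\text{ does not fix }z_O\}.$$

**Theorem 4.7.** *Let $X$ be a complete embedding satisfying $(*)$. Then $z_O$ depends only on $O$, and*
$$X_{\ge0}=\bigsqcup_O\ \bigsqcup_{v\in W^{J_O}w_{M_O}}\ \bigsqcup_{w\ge v}G_{v,w}\,T_{>0}\,z_O .$$
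*The piece indexed by $(O,v,w)$ is a cell of dimension $l(w)-l(v)+\dim Tz_O$. Its closure is a union of pieces, and is semialgebraically homeomorphic to a closed ball whose interior is that cell. In particular $X_{\ge0}$ is a regular CW complex. It is itself a closed ball of dimension $\dim X$.*

Proof. Assume first that $X$ is projective and that the bundle $\mathcal L$ in $(*)$ is defined on all of $X$. Replacing $\mathcal L$ by a power, we may assume that its section ring is generated in degree one. The affine cone $\mathcal X$ is then an affine embedding for $G\times\mathbf G_m$, where $\theta$ inverts the second factor.

We have $\Delta_\lambda\ge0$ on $\mathcal X_{\ge0}$. If both $p$ and $-p$ lie in $\mathcal X_{\ge0}$, then $\Delta_\lambda(gp)=0$ for all $g\in G_{>0}$ and all $\lambda$ of degree one. Since $G_{>0}$ is Zariski dense, $p=0$. Therefore
$$X_{\ge0}=(\mathcal X_{\ge0}-\{0\})/\mathbf R_{>0}.$$
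The orbits $O$ correspond to the faces $F\ne\{0\}$, and $z_O$ is the image of $z_F$. By 2.3–2.5, $M_O=M(F)$ and $J_O=J(F)$. Scaling acts on each nonzero cell by translations of the factor $A_{F,>0}$, so the quotient cells are Euclidean. The decomposition follows from 3.6, and the closure statement from 3.8. The quotient cells are regular everywhere, by 4.5 and 4.1(a).

In general, map a neighbourhood as in $(*)$ equivariantly into a projective space, by sections of a power of $\mathcal L$, and normalize the closure of its image. This realizes the neighbourhood as an open subset of a projective embedding of the kind just treated. The cells are defined orbit by orbit, in terms of $z_O$ alone. So the decomposition, the closure statement and the regularity of the cells hold in $X$ as well.

Since $X(\mathbf R)$ is compact, 4.2 shows that every closed cell is a ball. By 3.6, $X_{\ge0}$ is the closure of the top cell of the open orbit. ∎

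**4.8.** We spell out three cases.

(a) In the De Concini–Procesi compactification of $G/H$, the orbits are indexed by the $\tau$-stable sets $J$ with $I_\bullet\subset J\subset I$, and $M_O=I_\bullet$ for all of them. So the cells are indexed by the triples $(J,v,w)$ with $v\in W^Jw_\bullet$ and $w\ge v$. The dimension of a cell is $l(w)-l(v)$ plus the number of $\tau$-orbits in $J-I_\bullet$. Complete quadrics and complete skew forms are examples. If there are no odd pairs, the cells with $J=I$ are those of [B], by 1.2(d).

(b) Let $\psi$ be the anti-involution of $G$ that fixes $T$ pointwise and exchanges $x_i$ and $y_i$. Let $G\times G$ act on $G$ by $(g_1,g_2)\cdot g=g_1g\psi(g_2)$. The stabilizer of $1$ is the fixed group of $\theta(g_1,g_2)=(\psi(g_2)^{-1},\psi(g_1)^{-1})$, which has the form 1.3 with $I_\bullet=\varnothing$. There is no Hermitian factor, and $X_{\ge0}$ is the closure of $G_{>0}$. So 4.7 applies to every normal equivariant compactification of a reductive group, while 3.6 and 4.5 apply to every normal reductive monoid. For $X=\bar G$, 1.2(b) identifies our cells with those of [H, 3.16], and we obtain the regularity theorem of [HX] with semialgebraic homeomorphisms.

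(c) Suppose that $M$ contains no component of $I$, which is no restriction on $G/P_M$. Take $G$ semisimple, $I_\bullet=\varnothing$, $\tau=1$, and a dominant weight $\lambda$ with support $I-M$. Let $X$ be the normalized closure of the orbit of the $\mathfrak h$-fixed vector in $\mathbf P(V_{2\lambda})$. Its closed orbit is $G/P_M$, and the cells in it are the sets $\pi^M(\mathcal R_{v,w,>0})$. Thus the closed cells of [GKL] are also semialgebraic balls.
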